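\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\odd}{\mathrm{odd}}
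\newcommand{\even}{\mathrm{even}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}

\title{Cusp forms and genus one Gromov--Witten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gromov--Witten classes of a smooth projective variety are conjectured to be tautological. We prove this in genus one, for every target, curve class, and number of markings, provided that at most twelve insertions have odd degree. As an application, we show that Gromov--Witten classes of odd degree at most $13$ vanish in all genera. The proof uses $p$-isogenies to compare stable maps of class $\beta$ with stable maps of class $p\beta$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth complex projective variety $X$, a curve class $\beta \in H_2(X;\Z)$, and homogeneous insertions $\gamma_1, \dots, \gamma_n \in H^\bullet(X;\Q)$ determine a Gromov--Witten class
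\[
\Omega_{g,\beta}(\gamma_1, \dots, \gamma_n) := \st_* \Big( \prod_i \ev_i^* \gamma_i \cap [\MM_{g,n}(X,\beta)]^\vir \Big) \in H^\bullet(\MM_{g,n};\Q),
\]
where $\st$ forgets the map and stabilizes the curve. A conjecture of Levine and Pandharipande \cite{LP}, in the form given in \cite{ABPZ}, predicts that all of these classes are tautological. It is known for toric varieties and homogeneous spaces \cite{GP}, for targets with semisimple quantum cohomology \cite{Teleman}, for curves \cite{Janda}, and for complete intersections in projective space \cite{ABPZ}. Maulik and Ranganathan recently proved it for varieties that degenerate into pieces for which it is known \cite{MR}. Each of these results depends on special features of the target.

The conjecture implies that Gromov--Witten classes of odd degree vanish. In genus one it is equivalent to this vanishing, because the even cohomology of $\MM_{1,n}$ is tautological \cite{Petersen}. The odd cohomology is built from cusp forms for $\SL_2(\Z)$, and is nonzero for all $n \geq 11$. The axioms of Gromov--Witten theory do not exclude it: Pandharipande and Zvonkine constructed a cohomological field theory that takes a nonzero value in $H^{11,0}(\MM_{1,11})$, and asked whether non-tautological values can arise from a variety \cite{PZ}.

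Our main result restricts the cusp forms that can appear, with no hypothesis on the target.

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective variety, and suppose that exactly $m \geq 1$ of the classes $\gamma_1, \dots, \gamma_n$ have odd degree. Then, for every $\beta$,
\[
\Omega_{1,\beta}(\gamma_1, \dots, \gamma_n) \in \bigoplus_{|a-b| < m} H^{a,b}(\MM_{1,n}).
\]
\end{thm}

In other words, a cusp form of weight $w$ cannot contribute unless there are more than $w$ odd insertions. The bound does not involve the Hodge types of the insertions. It applies, for instance, when $H^\bullet(X)$ contains the motive of a cusp form, in which case neither Hodge theory nor Galois theory obstructs a nonzero contribution with a single odd insertion.

\begin{cor}\label{cor:taut}
Every genus one Gromov--Witten class with at most $12$ odd insertions, and any number of even insertions, is tautological.
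\end{cor}

\begin{cor}\label{cor:allgenera}
In every genus, and for arbitrary insertions, Gromov--Witten classes of odd degree at most $13$ vanish.
\end{cor}

We do not prove the conjecture in genus one without a bound on the number of odd insertions; Remark~\ref{rem:bound} explains where the bound is used. The first case left open is the following.

\begin{question}
Can a Gromov--Witten class with $13$ odd insertions be nonzero in $H^{15}(\MM_{1,13})$?
\end{question}

We deduce the two corollaries first, using the description of the odd cohomology of $\MM_{1,n}$ recalled in Lemma~\ref{lem:generators}, and then outline the proof of the theorem.

\begin{proof}[Proof of Corollary~\ref{cor:taut}]
The degree of the class has the same parity as $m$. If $m$ is even, the class is tautological by \cite{Petersen}. If $m$ is odd, then $m \leq 11$, and the class vanishes by Theorem~\ref{thm:main} and the last assertion of Lemma~\ref{lem:generators}.
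\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allgenera}]
We induct on $\dim \MM_{g,n}$. Let $\Omega$ be a Gromov--Witten class of odd degree $j \leq 13$. By the splitting axioms \cite{KM, Behrend} and the inductive hypothesis, $\Omega$ pulls back to zero under every gluing map. It is therefore orthogonal to all classes pushed forward from the boundary.

If $g \neq 1$, this forces $\Omega = 0$. Indeed, $H^j(\MM_{g,n}) = 0$ for odd $j \leq 11$ \cite{BFP, CLP11}. Moreover, $H_{13}(\MM_{g,n})$ is generated from $H^{11}(\MM_{1,11})$ by tautological operations \cite{CLP}, and so it is pushed forward from the boundary.

If $g = 1$ and $\Omega \neq 0$, then $\Omega$ pairs nontrivially with one of the classes $\eta_A$ of Lemma~\ref{lem:generators}, where $k = |A|$ is odd and $11 \leq k \leq n$. Hence $\Omega$ has a nonzero component with $|a-b| = k$. From $k + 2(n-k) = j \leq 13$ we get $n \leq k+1$. Since $m$ is odd, it follows that $m \leq k$, contradicting Theorem~\ref{thm:main}.
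\end{proof}

By the splitting axioms, Theorem~\ref{thm:main} reduces to the vanishing of the pairing of a Gromov--Witten class with the cusp form classes pulled back from $\MM_{1,k}$, for odd $k \geq m$. This pairing is recorded by a $1$-cocycle $c$ on $\SL_2(\Z)$ with values in integral binary forms of degree $k-1$; see \S\ref{sec:cocycle}. The technical heart of the paper is the following congruence.

\begin{prop}\label{prop:congruence}
Suppose that at most $k$ insertions are odd. For each sufficiently large prime $p$, there is an $r$ such that $c$ vanishes modulo $p$ on the principal congruence subgroup $\Gamma(p^r)$.
\end{prop}

A computation in the cohomology of finite groups then shows that $c$ is rationally a coboundary. To prove the proposition, we write down an equivariant index on $\MM_{1,pn}(X,p\beta)$ and evaluate it by the virtual Riemann--Roch formula. The maps that factor through a $p$-isogeny contribute values of $c$, divided by $p$. We arrange that every other nonzero contribution would have to come from a cusp form of weight greater than $p$. On the other hand, an argument with Galois representations shows that only finitely many cusp forms can be reached from the cohomology of powers of $X$ by algebraic correspondences. So the other contributions vanish when $p$ is large, and the integrality of the index yields the congruence.

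The idea of extracting information modulo $p$ from domains with a symmetry of order $p$ is familiar from quantum Steenrod operations \cite{Fukaya, Wilkins}. The description of Kawasaki strata in terms of cyclic covers comes from the work of Givental and Tonita on quantum $K$-theory \cite{GT, Givental}.

\section{Preliminaries}

Cohomology has rational coefficients unless otherwise stated. We may assume that $X$ is connected.

\subsection{Powers of the universal elliptic curve}\label{sec:powers}
Let $T = \R^2/\Z^2$, let $\Gamma = \SL_2(\Z)$, and let $V = H^1(T;\Z)$. We also regard elements of $V$ as homomorphisms $T \to \R/\Z$. Let $\cE^n$ be the $n$-fold fiber power of the universal elliptic curve over $\M_{1,1}$. Its quotient by the diagonal,
\[
\cP_n := \cE^n/\cE \cong \cE^{n-1},
\]
parametrizes smooth genus one curves with $n$ ordered points, not necessarily distinct. It contains $\M_{1,n}$ as an open substack, and its fiber over $\M_{1,1}$ is $T^n/T$.

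The $\Gamma$-module $H^j(T^s)$ is a direct sum of copies of $\Sym^d V_\Q$ with $d \equiv j \bmod 2$. For odd $j$ it has neither invariants nor coinvariants under any subgroup $\Gamma' \subset \Gamma$ of finite index. Let $B \to \M_{1,1}$ be the cover given by $\Gamma'$, and let $\cY \to B$ be the pullback of $\cE^s$, with fiber $Y = T^s$. The Leray spectral sequence then gives
\begin{equation}\label{eq:leray}
H^\odd(\cY) = H^1(\Gamma'; H^\even(Y)), \qquad H_c^\odd(\cY) = H^1_c(B; H^\even(Y)).
\end{equation}

We use the following facts from Eichler--Shimura theory \cite{Deligne}. The image $H^1_!$ of $H^1_c$ in $H^1(\M_{1,1}; \Sym^d V_\Q)$ is the weight $d+1$ part of both groups. It has Hodge types $(d+1,0)$ and $(0,d+1)$, and it vanishes for $d < 10$. With coefficients in $\overline{\Q}_\ell$, it is the direct sum of the two-dimensional Galois representations $\rho_f$ attached to the normalized cuspidal eigenforms $f$ of level one and weight $d+2$.

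For $v \in V$, let $v_i$ be its pullback from the $i$th factor of $T^k$, and set
\[
v^{[k]} := (v_2 - v_1) \cdots (v_k - v_1) \in H^{k-1}(T^k/T).
\]
These classes span a submodule $S_k \cong \Sym^{k-1} V_\Q$.

\subsection{Odd cohomology in genus one}
Let $\M_{1,n}^\rt \subset \MM_{1,n}$ be the open locus of curves that have a smooth component of genus one. We call this component the \emph{core}. The rest of the curve consists of trees of rational curves, which we call \emph{tails}. If $A \subset \{1, \dots, n\}$ has $k$ elements, then contracting the tails and retaining the markings in $A$ gives a proper map $\M_{1,n}^\rt \to \cP_k$. For
\[
\eta \in H^1_c(\M_{1,1}; S_k) \subset H^k_c(\cP_k), \qquad k \text{ odd},
\]
let $\eta_A \in H^k(\MM_{1,n})$ be the class obtained by pulling back and extending by zero. The following lemma is known \cite{Petersen, CLP}. We include a proof because we need the generators to have compact support.

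\begin{lemma}\label{lem:generators}
Let $k$ be odd. Then $H^k(\MM_{1,n})$ is spanned by pushforwards from the boundary together with the classes $\eta_A$ for $|A| = k$. The latter lie in $H^{k,0} \oplus H^{0,k}$, and vanish if $k < 11$. Furthermore, $H^{a,b}(\MM_{1,n}) = 0$ whenever $a - b$ is odd and $|a-b| < 11$.
\end{lemma}

\begin{proof}
The quotient of $H^k(\MM_{1,n})$ by the pushforwards from the boundary is $W_kH^k(\M_{1,n})$, and $W_kH^k(\cP_n)$ surjects onto it \cite{Hodge}. By \S\ref{sec:powers}, the group $W_kH^k(\cP_n)$ is the image of $H^1_c(\M_{1,1}; H^{k-1}(T^n/T))$.

Identify $T^n/T$ with $T^{n-1}$, using the first point as origin, and consider the ideal generated by the classes of the divisors where two of the $n$ points coincide. It contains $H^2(T)$ in each factor, and $\Lambda^2 V \subset V \otimes V$ in each pair of factors. So $H^{k-1}(T^n/T)$ is spanned by elements of this ideal and by the copies of $S_k$ indexed by the sets $A$ that contain $1$. The modules involved are semisimple, so there is a corresponding spanning statement for $H^1_c$. Multiples of the divisor classes restrict to zero on $\M_{1,n}$, and the first assertion follows.

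The map $\eta \mapsto \eta_A$ takes values in a pure Hodge structure of weight $k$, and hence factors through $H^1_!$. This proves the second assertion. The third follows by induction on $n$, since the cohomology of each $\MM_{0,n'}$ is algebraic.
\end{proof}

\subsection{The cocycle of a Gromov--Witten class}\label{sec:cocycle}
Let $k$ be odd, with $11 \leq k \leq n$. Write $D = \int_\beta c_1(X) + n$ for the virtual dimension of $\MM_{1,n}(X,\beta)$. The pairing of $\Omega_{1,\beta}(\gamma_1, \dots, \gamma_n)$ with a class of degree $k$ is zero unless
\begin{equation}\label{eq:degree}
\textstyle\sum_i \deg \gamma_i = 2D - k,
\end{equation}
and we now assume this equality. In particular, $m$ is odd.

Let $\M_{1,n}^\rt(X,\beta)$ be the preimage of $\M_{1,n}^\rt$, and let $\varphi \colon \M_{1,n}^\rt(X,\beta) \to \cP_k$ be the proper map given by the first $k$ markings. Set
\[
\theta := \varphi_* \Big( \prod_i \ev_i^*\gamma_i \cap [\M_{1,n}^\rt(X,\beta)]^\vir \Big) \in H^k(\cP_k) = H^1(\Gamma; H^{k-1}(T^k/T)).
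\]
Choose a representing cocycle, also denoted $\theta$, and define
\[
c(g)(v) := \int_{T^k/T} \theta(g) \, v^{[k]}, \qquad g \in \Gamma, \ v \in V.
\]
Then $c$ is a cocycle with values in the dual of $S_k$, which is the space of homogeneous polynomials of degree $k-1$ on $V$. For $A = \{1, \dots, k\}$, the projection formula gives
\begin{equation}\label{eq:pairing}
\int_{\MM_{1,n}} \Omega_{1,\beta}(\gamma_1, \dots, \gamma_n) \, \eta_A = \pm \langle [c], \eta \rangle.
\end{equation}
After multiplying the insertions by positive integers, we may assume that each $\gamma_i$ is the Chern character of a class in the topological $K$-theory of $X$. Since $\Gamma$ is finitely generated, we may also assume that all of the polynomials $c(g)$ have integer coefficients. This is the cocycle of Proposition~\ref{prop:congruence}.

\subsection{Equivariant $K$-theory}\label{sec:K}
Let a finite abelian group $G$ act on a space $Z$. For $\sigma \in G$ and $x \in K^\bullet_G(Z)$, decompose the restriction of $x$ to $Z^\sigma$ into eigenclasses $x_\lambda$ for $\sigma$, and set
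\[
\ch_\sigma(x) := \sum_\lambda \lambda \ch(x_\lambda) \in H^\bullet(Z^\sigma;\CC).
\]
This is multiplicative in $x$. We need two constructions for the group $\Z/p$, where $p$ is an odd prime.

The representation $\R^p/\R$ of $\Z/p$ has a complex structure with eigenvalues $\zeta, \dots, \zeta^{(p-1)/2}$, where $\zeta = e^{2\pi i/p}$. After multiplying its Thom class by a character, we may assume that the restriction of the Thom class to the origin has trace
\[
e(a) := \prod_{j=1}^{(p-1)/2} \big( \zeta^{-aj/2} - \zeta^{aj/2} \big)
\]
at $a \in \Z/p$, with exponents computed modulo $p$. Note that
\begin{equation}\label{eq:gauss}
e(a)^2 = (-1)^{(p-1)/2} p \qquad \text{for } a \neq 0.
\end{equation}

The first construction is the external $p$th power \cite{Atiyah}. For $x \in K^0_c(Z)$, this is a class in $K^0_{\Z/p,c}(Z^p)$ whose image under $\ch_a$, for $a \neq 0$, is $\ch(\psi^p x)$. Suppose $\gamma \in H^j(X)$ is the Chern character of an integral class $x$. If $j$ is even, we take $Z = X$. If $j$ is odd, we take $Z = X \times \R$ and then apply the Thom isomorphism for $\R^p/\R$. In either case we obtain $P(\gamma) \in K^j_{\Z/p}(X^p)$ such that, for $a \neq 0$,
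\begin{equation}\label{eq:power}
\ch_a P(\gamma) = \begin{cases} p^{j/2} \, \gamma & \text{for $j$ even,} \\ e(a)^{-1} p^{(j+1)/2} \, \gamma & \text{for $j$ odd.} \end{cases}
\end{equation}

For the second construction, note that the point $(j/p)_{j \in \Z/p}$ of $(\R/\Z)^p/(\R/\Z)$ is fixed, with tangent space $\R^p/\R$. Extend the Thom class by zero from a small neighborhood of this point, and pull it back by $v \in V$. The result is a class
\[
\tau(v) \in K^0_{\Z/p}(T^p/T).
\]
The fixed points of $T^p/T$ are the points $(jb)_{j \in \Z/p}$ for $b \in T[p]$, and we label them by $b$. By construction,
\begin{equation}\label{eq:tau}
\ch_0 \tau(v) = \pm v^{[p]}, \qquad \ch_a \tau(v)|_b = \begin{cases} e(a) & \text{if } v(b) = 1/p, \\ 0 & \text{otherwise,} \end{cases} \quad \text{for } a \neq 0.
\end{equation}

Finally, we use a theorem of Davis and L\"uck \cite{DL}: if $\Z/p$ acts linearly on a lattice, freely away from the origin, then the equivariant $K$-theory of the associated torus is a finitely generated free abelian group. This applies to $T^p/T$, whose lattice is $\Z[\zeta]^2$.

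\subsection{Virtual Riemann--Roch and integrality}\label{sec:RR}
Let $G$ act on a Deligne--Mumford stack $M$ with an equivariant perfect obstruction theory. Assume that $[M/G]$ is a quotient stack with quasi-projective coarse space. For $\sigma \in G$, let $M^\sigma$ be the stack of pairs consisting of a point of $M$ and an isomorphism $h$ with its translate by $\sigma$. Thus $h$ is an automorphism of the corresponding point of $[M/G]$.

On each connected component $F$ of $M^\sigma$, the action of $h$ splits the obstruction theory into a fixed part, which defines $[F]^\vir$ and $T_F^\vir$, and a moving part $N_F^\vir$. Set
\[
A_F := \frac{\td(T_F^\vir)}{\ch_h \lambda_{-1}\big((N_F^\vir)^\vee\big)}.
\]
Let $\Psi \colon M \to W$ be a proper equivariant map to a smooth quasi-projective variety, and define $A_{W^\sigma}$ in the same way. For an algebraic class $x \in K^0([M/G])$, the virtual Kawasaki formula is the identity
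\begin{equation}\label{eq:RR}
\ch_\sigma \big( \Psi_*(x \otimes \cO^\vir) \big) A_{W^\sigma} \cap [W^\sigma] = \sum_{F \subset M^\sigma} \Psi_* \big( \ch_h(x) A_F \cap [F]^\vir \big)
\end{equation}
in the Borel--Moore homology of $W^\sigma$. It is the Riemann--Roch theorem for Deligne--Mumford stacks \cite{Kawasaki, Toen}, combined with the localization and Riemann--Roch formulas for virtual structure sheaves \cite{Tonita, RS}.

The coefficients in \eqref{eq:RR} lie in a cyclotomic field. Let $\kk$ be its completion at a prime above $p$, with ring of integers $\oo$. Call a component $F$ \emph{$p$-primary} if the order of $h$ on $F$ is a power of $p$, possibly $1$.

\begin{lemma}\label{lem:integral}
For every compactly supported topological class $y \in K^0_{G,c}(W)$, we have
\[
\frac{1}{|G|} \sum_{\sigma \in G} \ \sum_{\substack{F \subset M^\sigma \\ p\text{-primary}}} \int_{[F]^\vir} \Psi^*\ch_\sigma(y) \, A_F \ \in \ \oo.
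\]
\end{lemma}

\begin{proof}
The product $y \cdot \Psi_*(x \otimes \cO^\vir)$ has compact support, so it has an index in the representation ring of $G$. The character of this index is given by the fixed point formula \cite{AS}, and its average over $G$ is an integer. By \eqref{eq:RR}, this says that
\begin{equation}\label{eq:integer}
\frac{1}{|G|} \sum_{\sigma} \sum_{F \subset M^\sigma} \int_{[F]^\vir} \Psi^*\ch_\sigma(y) \ch_h(x) A_F \ \in \ \Z.
\end{equation}

Choose a vector bundle $U$ on $[M/G]$ on which all stabilizers act faithfully. Let $s$ be its rank, let $q$ be the order of the residue field of $\oo$, and set
\[
x_0 = \prod_{i=1}^s \Big( 1 - \big( \Lambda^i U - \tbinom{s}{i} \big)^{q-1} \Big).
\]
A component is $p$-primary if and only if all eigenvalues of $h$ on $U$ reduce to $1$ in the residue field. This holds if and only if the trace of $h$ on $\Lambda^i U$ reduces to $\binom{s}{i}$ for all $i$. So the degree zero part of $\ch_h(x_0)$ reduces to $1$ on the $p$-primary components, and to $0$ on the others. The part of positive degree is nilpotent. It follows that, as $j \to \infty$, the class $\ch_h(x_0)^{p^j}$ converges in $H^\bullet(F;\kk)$ to $1$ in the first case and to $0$ in the second. Now take $x = x_0^{p^j}$ in \eqref{eq:integer} and pass to the limit.
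\end{proof}

\section{A finiteness theorem for cusp forms}

In this section we bound the weights of the cusp forms that can be reached from $X$ by algebraic correspondences. It is essential that the bound is uniform over all powers of $X$.

\begin{prop}\label{prop:finite}
There is an integer $d(X)$ with the following property. Let $N, s \geq 0$, let $Z$ be an algebraic cycle on $X^N \times \cE^s$, and let $\gamma \in H^\odd(X^N)$. Then
\[
Z_*\gamma \in H^\odd(\cE^s) = H^1(\Gamma; H^\even(T^s))
\]
is represented by a cocycle with values in the sum of the summands $\Sym^d V_\Q$ with $d \leq d(X)$.
\end{prop}

\begin{proof}
Fix a prime $\ell$ and a model of $X$ over a finitely generated field $L \subset \CC$. Let $\mathbb{G}$ be the identity component of the Zariski closure of the image of the absolute Galois group $G_L$, acting on
\[
H^\bullet(X;\overline{\Q}_\ell) \oplus \overline{\Q}_\ell(1).
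\]
Replacing $L$ by a finitely generated extension replaces this image by an open subgroup, and does not change $\mathbb{G}$.

Suppose that $Z_*\gamma$ has a nonzero component in a copy of $H^1(\M_{1,1};\Sym^d V_\Q)$. We may assume that $Z$ and $\gamma$ are homogeneous. Since $H^\bullet(X^N)$ is pure, the image of $Z_*$ lies in the part of lowest weight, so the component lies in $H^1_!$. Enlarge $L$ so that $Z$ is defined over $L$ and $G_L$ maps into $\mathbb{G}$. We obtain a nonzero $G_L$-equivariant map
\[
H^i(X^N;\overline{\Q}_\ell)(j) \longrightarrow \rho_f
\]
for some $i$, $j$, and some cuspidal eigenform $f$ of level one and weight $d+2$.

Forms of level one do not have complex multiplication, so $\rho_f$ remains irreducible on every open subgroup of $G_\Q$ \cite{Ribet}. The image of $G_L$ in $G_\Q$ is open. Hence the map above is surjective, and $\rho_f|_{G_L}$ factors through an irreducible algebraic representation of the connected group $\mathbb{G}$. This representation induces a surjection $\mathbb{G} \to \mathrm{PGL}_2$.

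Up to conjugation in $\mathrm{PGL}_2$, there are only finitely many such surjections: at most one for each simple factor of the adjoint quotient of $\mathbb{G}$. If $f$ and $f'$ give conjugate surjections, then $\mathrm{ad}^0 \rho_f$ and $\mathrm{ad}^0\rho_{f'}$ are isomorphic on an open subgroup of $G_\Q$. The Hodge--Tate weights of $\mathrm{ad}^0\rho_f$ are $0$ and $\pm(d+1)$ \cite{Faltings}, so $f$ and $f'$ have the same weight. Thus only finitely many values of $d$ occur.
\end{proof}

\section{Stable maps of class $p\beta$}

In this section and the next, we fix the data of \S\ref{sec:cocycle} and assume that $m \leq k$. Choose an ample divisor $H$ on $X$ and a prime
\[
p > \max\{ d(X), \ H \cdot \beta, \ k+2 \}
\]
such that $H_2(X;\Z)$ has no $p$-torsion. Since $m \leq k \leq n$, we can also choose a subset $I \subset \{1, \dots, n\}$ of size $k$ that contains every index $i$ for which $\gamma_i$ is odd.

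\subsection{The moduli space}
Let $B \to \M_{1,1}$ be the modular curve of level $\Gamma(p)$. It is a smooth affine curve with free fundamental group $\Gamma(p)$. The $p$-torsion of its universal elliptic curve $J$ is identified with $T[p]$. Set
\[
M := \M_{1,pn}^\rt(X,p\beta) \times_{\M_{1,1}} B,
\]
where a stable map is sent to the Jacobian of its core. We label the markings $x_{i,j}$, with $1 \leq i \leq n$ and $j \in \Z/p$, and write $z_{i,j}$ for their images in the core. The group
\[
G := (\Z/p)^n
\]
acts on $M$, with the $i$th factor cyclically permuting the markings $x_{i,j}$. Stacks of stable maps are quotient stacks with projective coarse spaces (see \cite{GP}), and it follows that $M$ satisfies the hypotheses of \S\ref{sec:RR}.

Consider the abelian scheme over $B$
\[
\cY := (J^p/J)^I \times_B (J^k/J), \qquad \text{with fiber} \quad Y := (T^p/T)^I \times (T^k/T).
\]
For $i \in I$, the $i$th factor of $G$ acts on the $i$th copy of $J^p/J$. The other factors of $G$ act trivially, and all of $G$ acts trivially on $J^k/J$. There is an equivariant map $M \to \cY$, whose coordinates are the tuples $(z_{i,j})_j$ for $i \in I$, together with the tuple of divisor classes
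\begin{equation}\label{eq:sum}
\Big( \sum_j z_{1,j}, \ \dots, \ \sum_j z_{k,j} \Big) \in J^k/J.
\end{equation}
Combining it with the evaluation maps gives an equivariant map
\[
\Psi \colon M \to W := X^{pn} \times \cY,
\]
which is proper because $M$ is proper over $B$.

\subsection{Fixed loci}
Let $\sigma = (a_1, \dots, a_n) \in G$. A point of $M^\sigma$ is a stable map $u \colon C \to X$ with level structure, together with an automorphism $h$ of $C$ that preserves $u$ and the level structure, and satisfies $h(x_{i,j}) = x_{i,j+a_i}$. Such an $h$ acts trivially on the Jacobian, so it acts on the core as translation by some $t$. Then
\begin{equation}\label{eq:translate}
z_{i,j+a_i} = z_{i,j} + t \qquad \text{for all } i, j.
\end{equation}
It follows that $t \in T[p]$, and that $t$ is locally constant on $M^\sigma$. If $t \neq 0$, then every $a_i$ is nonzero. If $i \in I$ and $a_i \neq 0$, then the image in the $i$th copy of $J^p/J$ is the fixed point $b = t/a_i$.

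For $t \neq 0$, let $M_t$ be the base change of $\M_{1,n}^\rt(X,\beta)$ along the \'etale map $B \to \M_{1,1}$ that classifies $J_t := J/\langle t \rangle$. Let $\hat\pi \colon J_t \to J$ be the isogeny induced by multiplication by $p$.

\begin{lemma}\label{lem:covers}
Suppose that $t \neq 0$ and that all $a_i$ are nonzero. Let $F_{\sigma,t}$ be the union of the $p$-primary components of $M^\sigma$ on which $h$ translates the core by $t$. Then the following hold.
\begin{enumerate}
\item There is a finite \'etale map $F_{\sigma,t} \to M_t$ of degree $p^{n-1}$, compatible with the evaluation maps, and $[F_{\sigma,t}]^\vir$ is the pullback of $[M_t]^\vir$.
\item The degree zero part of $A_F$ is $p^{-D}$ on each component $F$ of $F_{\sigma,t}$.
\item On $F_{\sigma,t}$, the map \eqref{eq:sum} is the composite
\[
F_{\sigma,t} \longrightarrow M_t \xrightarrow{\ \varphi \ } J_t^k/J_t \xrightarrow{\ \hat\pi \ } J^k/J.
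\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $h^p = 1$. Since $t \neq 0$, the tails are permuted by $h$ in orbits of length $p$. So each tail has $H$-degree at most $H \cdot \beta$, which is less than $p$. The automorphism $h^p$ has $p$-power order, and fixes the core and all markings.

Consider its action on one tail. If it moved a component, it would permute at least $p$ disjoint branches transitively. These branches carry no markings, so by stability each has positive degree, which is impossible. Hence $h^p$ preserves every component and fixes every node. It is trivial on the contracted components, each of which has three special points. It is also trivial on the other components, because they have degree less than $p$. Thus $h^p = 1$ at every geometric point. The same then holds in families, since automorphism groups are unramified.

It follows that $h$ generates a free action of $\Z/p$ on $C$. The quotient $C' = C/\langle h \rangle$ has $n$ markings $x_i$, the images of the $x_{i,j}$, and the Jacobian of its core is $J_t$. The induced map $u' \colon C' \to X$ is stable. It has class $\beta$, because $H_2(X;\Z)$ has no $p$-torsion. This defines the map to $M_t$.

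Conversely, given a family in $M_t$, identify the core of $C'$ with $J_t$ by taking the image of $x_1$ as origin. Then $C$ is recovered as $C' \times_{J_t} J$, with $h$ the translation by $t$ and $x_{1,0}$ the lift of $x_1$ over the origin of $J$. It remains to choose one of the $p$ lifts $x_{i,0}$ of $x_i$ for each $i \geq 2$. The other markings are then determined by $h(x_{i,j}) = x_{i,j+a_i}$. So the map is finite \'etale of degree $p^{n-1}$.

The virtual tangent complex at $u'$ is $R\Gamma(C', \cN)$, where $\cN$ is the cone of the map from the tangent complex of $C'$, twisted by $-\sum x_i$, to $u'^*T_X$. Since $C \to C'$ is \'etale, the corresponding complex on $C$ is the pullback of $\cN$. The pushforward of $\cO_C$ is a sum of eigensheaves $L_0 \oplus \cdots \oplus L_{p-1}$, where $L_0 = \cO_{C'}$ and each $L_j$ is a torsion line bundle. Hence the virtual tangent complex at $u$ decomposes under $h$ as
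\[
\bigoplus_{j=0}^{p-1} R\Gamma(C', \cN \otimes L_j),
\]
compatibly with deformations and obstructions, and in families. The fixed part is the obstruction theory of $M_t$, which proves (1). Each summand has virtual rank $D$, because $L_j$ has degree zero on every component. So the degree zero part of $A_F$ is $\prod_{j=1}^{p-1} (1-\zeta^j)^{-D} = p^{-D}$, which proves (2). Finally, \eqref{eq:translate} gives $\sum_j z_{i,j} - \sum_j z_{1,j} = p(z_{i,0} - z_{1,0})$, which proves (3).
\end{proof}

\section{The congruence}

Let $P = P(\gamma_1) \times \cdots \times P(\gamma_n)$. Since $m$ is odd, this is a class in $K^1_G(X^{pn})$. For $\sigma \in G$, let $\theta_\sigma$ be the pushforward to $\cY^\sigma$ of
\[
\sum_{\substack{F \subset M^\sigma \\ p\text{-primary}}} \Psi^*\ch_\sigma(P) \, A_F \cap [F]^\vir.
\]
Each component of $\cY^\sigma$ is a fiber power of $J$. By \eqref{eq:leray}, we may therefore regard $\theta_\sigma$ as an element of $H^1(\Gamma(p); H^\even(Y^\sigma;\kk))$.

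\subsection{Limits of cocycles}
Fix a sequence $g_r \in \Gamma(p^r)$, for $r \geq 1$, and a nonprincipal ultrafilter on the set of indices $r$. All limits below are taken along this ultrafilter.

Let $\xi$ be a cocycle on $\Gamma(p)$ with values in an algebraic representation of $\SL_2$ over $\kk$. Its values are bounded, because $\Gamma(p)$ is finitely generated and preserves a lattice. So the limit
\[
\xi(g_\infty) := \lim_r \xi(g_r)
\]
exists. It vanishes when $\xi$ is a coboundary, since $g_r \to 1$ in $\SL_2(\Z_p)$. Thus $\xi(g_\infty)$ depends only on the cohomology class of $\xi$. It is linear in $\xi$, and natural in the representation.

\begin{lemma}\label{lem:limit}
For every $z \in K^0_G(Y)$, we have
\[
\chi(z) := p^{-n} \sum_{\sigma \in G} \int_{Y^\sigma} \theta_\sigma(g_\infty) \ch_\sigma(z) \ \in \ \oo.
\]
\end{lemma}

\begin{proof}
Let $\bK = K^0_G(Y)$. By the theorem of Davis and L\"uck and the K\"unneth formula, $\bK$ is a finitely generated free abelian group. The maps $\ch_\sigma$ embed $\bK \otimes \kk$ in $\bigoplus_\sigma H^\even(Y^\sigma;\kk)$. Since $\Gamma(p)$ preserves each component of each $Y^\sigma$, it acts on $\bK \otimes \kk$ through an algebraic representation. The formula
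\[
\xi(g)(z) = p^{-n} \sum_\sigma \int_{Y^\sigma} \theta_\sigma(g) \ch_\sigma(z)
\]
defines a class $\xi \in H^1(\Gamma(p); \Hom(\bK,\kk))$. It suffices to show that $\xi$ is represented by a cocycle with values in $\Hom(\bK,\oo)$.

We regard $\xi$ as a linear function on
\[
H_1(\Gamma(p);\bK) \cong H^1_c(B;\bK).
\]
The Leray spectral sequence for the compactly supported equivariant $K$-theory of $\cY \to B$ is concentrated in the columns $H^1_c$ and $H^2_c$. Hence every $w \in H^1_c(B;\bK)$ lifts to a class $y \in K^1_{G,c}(\cY)$. By \eqref{eq:leray}, the class $\ch_\sigma(y)$ is the image of $w$ in $H^1_c(B; H^\even(Y^\sigma;\kk))$. So, up to an overall sign, the value of $\xi$ on $w$ is the number in Lemma~\ref{lem:integral} for the class $P \times y \in K^0_{G,c}(W)$. It therefore lies in $\oo$.

Now choose $s$ free generators of $\Gamma(p)$. Then $H_1(\Gamma(p);\bK)$ is the kernel of a homomorphism $\bK^s \to \bK$. It is a direct summand of $\bK^s$, because $\bK$ is torsion free. So our function extends to a homomorphism $\bK^s \to \oo$, and such an extension is the required cocycle.
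\end{proof}

\subsection{Evaluation on test classes}
For $v \in V$, let $\epsilon(v) \in K^0(T^k/T)$ be the product of $k-1$ classes pulled back from $K^1(\R/\Z)$ whose Chern character is $v^{[k]}$. Fix an index $i_0 \in I$ such that $\gamma_{i_0}$ is odd. For $v, v' \in V$, define
\[
z(v,v') := \tau(v') \times \prod_{i \in I \smallsetminus \{i_0\}} \tau(v) \times \epsilon(v) \ \in \ K^0_G(Y),
\]
with $\tau(v')$ placed in the factor indexed by $i_0$.

For each subgroup $\Lambda \subset T[p]$ of order $p$, choose $\alpha_\Lambda \in \mathrm{GL}_2(\Q)$ of positive determinant such that $\alpha_\Lambda \Z^2$ is the preimage of $\Lambda$ in $\R^2$. If $t$ generates $\Lambda$, then $\alpha_\Lambda$ identifies $T$ with the fiber of $J_t$. Under this identification, $g \in \Gamma(p)$ acts by $\alpha_\Lambda^{-1} g \alpha_\Lambda$, and $\hat\pi$ is given by $p\alpha_\Lambda$. Set
\[
\Phi_\Lambda(v) := \lim_r \ c\big(\alpha_\Lambda^{-1} g_r \alpha_\Lambda\big)(v \circ p\alpha_\Lambda) \ \in \ \Z_p.
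\]

\begin{prop}\label{prop:evaluate}
Suppose that $v$ and $v'$ are either equal or linearly independent. Then
\[
\chi(z(v,v')) = \pm \frac{(p-1)^{n-k+1}}{p} \sum_\Lambda \Phi_\Lambda(v),
\]
where $\Lambda$ runs over the subgroups of order $p$ on which neither $v$ nor $v'$ vanishes.
\end{prop}

\begin{proof}
Write $z = z(v,v')$. We divide the contributions to $\chi(z)$ into three types.

\emph{Type 1: $a_i = 0$ for all $i \in I$.} Here $\cY^\sigma = \cY$. The class $\theta_\sigma$ is obtained by applying to $\ch_\sigma(P)$ the correspondence
\[
\sum_{\substack{F \subset M^\sigma \\ p\text{-primary}}} \Psi_*(A_F \cap [F]^\vir).
\]
This is a $\kk$-linear combination of algebraic cycles on the product of $\cY$ with a power of $X$. It is invariant under the deck group $\SL_2(\FF_p)$ of $B \to \M_{1,1}$, so it is pulled back from level one. By Proposition~\ref{prop:finite}, the limit $\theta_\sigma(g_\infty)$ lies in the sum of the summands $\Sym^d V$ of $H^\bullet(Y;\kk)$ with $d \leq d(X)$.

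On the other hand, write $H^1(Y) = V \otimes \Q^s$. By \eqref{eq:tau}, the class $\ch_\sigma(z)$ is a product of $p-1$ elements of $v' \otimes \Q^s$ and
\[
(k-1)(p-1) + (k-1) = p(k-1)
\]
elements of $v \otimes \Q^s$. Choose a maximal torus of $\SL_2$ for which $v$ has weight $1$, and $v'$ has weight $\pm 1$. Then $\ch_\sigma(z)$ is a weight vector of weight at least $p(k-1) - (p-1) > p$. So it lies in the sum of the summands $\Sym^d V$ with $d > p > d(X)$. Distinct isotypic components are orthogonal for the intersection pairing, and hence the contribution of $\sigma$ is zero.

\emph{Type 2: $a_i \neq 0$ for some $i \in I$, and $t = 0$.} These components map to the fixed point $b = 0$ in the $i$th copy of $J^p/J$. There $\ch_\sigma(z)$ vanishes, by \eqref{eq:tau}. Again the contribution is zero.

\emph{Type 3: $t \neq 0$.} These are the loci $F_{\sigma,t}$ of Lemma~\ref{lem:covers}. Define $v[t] \in \Z/p$ by $v(t) = v[t]/p$. By \eqref{eq:tau}, the class $\ch_\sigma(z)$ vanishes on the image of $F_{\sigma,t}$ unless
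\[
a_{i_0} = v'[t], \qquad a_i = v[t] \quad \text{for } i \in I \smallsetminus \{i_0\}.
\]
So only those $t$ with $v[t] \neq 0$ and $v'[t] \neq 0$ contribute. For each of them there are $(p-1)^{n-k}$ choices of $\sigma$, as the $a_i$ for $i \notin I$ are arbitrary nonzero elements.

Fix one such pair $(\sigma,t)$. By \eqref{eq:power} and \eqref{eq:degree},
\[
\ch_\sigma(P) = p^{D - (k-m)/2} \prod_{\gamma_i \text{ odd}} e(a_i)^{-1} \cdot \gamma_1 \times \cdots \times \gamma_n,
\]
while on the image of $F_{\sigma,t}$ we have $\ch_\sigma(z) = \prod_{i \in I} e(a_i) \cdot v^{[k]}$. The set $I$ contains all of the odd indices, including $i_0$. Its remaining $k - m$ elements have $a_i = v[t]$, and $k-m$ is even. By \eqref{eq:gauss}, the product of the two scalar factors is
\[
p^{D-(k-m)/2} \, e(v[t])^{k-m} = (-1)^{(p-1)(k-m)/4} \, p^D,
\]
which does not depend on $\sigma$ or $t$.

Only the degree $k$ part of $\theta_\sigma$ pairs with $v^{[k]}$. By \eqref{eq:degree}, this part comes from the degree zero term $p^{-D}$ of $A_F$. Parts (1) and (3) of Lemma~\ref{lem:covers} now show that the contribution of $F_{\sigma,t}$ to $\chi(z)$ is
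\[
\pm \, p^{-n} \cdot p^D \cdot p^{-D} \cdot p^{n-1} \cdot \Phi_{\langle t \rangle}(v) = \pm \, p^{-1} \Phi_{\langle t \rangle}(v),
\]
with the same sign for all $\sigma$ and $t$. Each $\Lambda$ has $p-1$ generators, and the formula follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:congruence}}
Let $v'$ and $v$ be the first and second coordinates on $T$. The only subgroup of order $p$ on which $v'$ vanishes is $\Lambda_0 = \langle (0,1/p) \rangle$, and $v$ does not vanish on it. Apply Lemma~\ref{lem:limit} and Proposition~\ref{prop:evaluate} to $z(v,v)$ and to $z(v,v')$. Both of the resulting sums $\sum_\Lambda \Phi_\Lambda(v)$ lie in $p\Z_p$, and they differ by the single term $\Phi_{\Lambda_0}(v)$. For $\Lambda_0$ we may take $\alpha = \mathrm{diag}(1,1/p)$, so that $v \circ p\alpha = v$. We conclude that
\begin{equation}\label{eq:final}
\lim_r \ c(\alpha^{-1} g_r \alpha)(v) \in p\Z_p
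\end{equation}
for every sequence $g_r \in \Gamma(p^r)$.

Suppose that for each $r$ there were an element $g'_r \in \Gamma(p^{r+1})$ with $c(g'_r)(v) \not\equiv 0 \bmod p$. Then $g_r = \alpha g'_r \alpha^{-1}$ would lie in $\Gamma(p^r)$, and the limit in \eqref{eq:final} would be a unit. So there is an $r \geq 1$ such that $c(g)(v) \equiv 0 \bmod p$ for all $g \in \Gamma(p^r)$.

Modulo $p$, the restriction of $c$ to the normal subgroup $\Gamma(p^r)$ is a $\Gamma$-equivariant homomorphism. Moreover, $\Gamma$ acts transitively on the nonzero elements of $V/pV$. Hence, for $g \in \Gamma(p^r)$, the polynomial $c(g)$ vanishes at every point of $V/pV$. Its degree $k-1$ is less than $p$, so it is zero modulo $p$. \qed

\begin{remark}\label{rem:bound}
The hypothesis $m \leq k$ enters only through the choice of $I$. If an odd index $i$ were left out of $I$, we would have to sum $e(a_i)^{-1}$ over all nonzero $a_i$, and this sum is zero. If instead $I$ were enlarged to have $k+2$ elements, the contributions of type 3 would be multiplied by $\pm p$, and Lemma~\ref{lem:limit} would give no information about $c$.
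\end{remark}

\section{Vanishing of the cuspidal components}

\subsection{Cocycles that vanish on a congruence subgroup}
We need the following standard computation.

\begin{lemma}\label{lem:finitegroup}
If $2 < d < p-3$, then $H^1(\SL_2(\Z/p^r); \Sym^d \FF_p^2) = 0$ for all $r \geq 1$.
\end{lemma}

\begin{proof}
Write $S = \Sym^d \FF_p^2$, which is an irreducible representation of $\SL_2(\FF_p)$. Every homomorphism $\Gamma(p)/\Gamma(p^r) \to S$ kills the image of $\Gamma(p^2)$, which consists of $p$th powers. The quotient $\Gamma(p)/\Gamma(p^2)$ is isomorphic to $\Sym^2 \FF_p^2$, so no nonzero homomorphism of this kind is equivariant. By inflation and restriction, we may assume that $r = 1$.

Let $U \subset \SL_2(\FF_p)$ be the Sylow $p$-subgroup of upper unipotent matrices. Then $H^1(\SL_2(\FF_p);S)$ injects into the part of $H^1(U;S)$ fixed by the diagonal torus. A generator of $U$ acts on $S$ by a single Jordan block of size $d+1 < p$. So $H^1(U;S)$ is the tensor product of the line of coinvariants of $S$ with $\Hom(U,\FF_p)$. The torus acts on it with weight $-d-2$, which is nontrivial because $0 < d+2 < p-1$.
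\end{proof}

\begin{prop}\label{prop:orthogonal}
Let $k$ be odd, and suppose that at most $k$ insertions are odd. Then $\Omega_{1,\beta}(\gamma_1, \dots, \gamma_n)$ is orthogonal to every class $\eta_A$ with $|A| = k$.
\end{prop}

\begin{proof}
We may assume that $k \geq 11$, that $A = \{1, \dots, k\}$, and that \eqref{eq:degree} holds. By Proposition~\ref{prop:congruence}, for every large prime $p$, the reduction of $c$ modulo $p$ is inflated from some $\SL_2(\Z/p^r)$. It is a coboundary, by Lemma~\ref{lem:finitegroup}. So the class of $c$ in the finitely generated group $H^1(\Gamma;\Sym^{k-1}\Z^2)$ is divisible by all large primes, and is therefore torsion. The proposition now follows from \eqref{eq:pairing}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
If $m$ is even, then the class is tautological by \cite{Petersen}, and so it has only components with $a = b$. If $m$ is odd, then only odd values of $|a-b|$ occur. Fix an odd integer $k \geq 1$, and let $\Pi_k$ be the projection onto the sum of the $H^{a,b}$ with $|a-b| = k$. It suffices to show that
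\[
\xi := \Pi_k \, \Omega_{1,\beta}(\gamma_1, \dots, \gamma_n)
\]
vanishes whenever at most $k$ insertions are odd. We induct on $n$.

The pullback of $\xi$ to $\MM_{0,n+2}$ vanishes, since this space has no odd cohomology. Next, consider the boundary divisor on which the markings in a set $S$, with $|S| \geq 2$, lie on a rational tail. By the splitting axiom, the pullback of $\xi$ is a linear combination of classes
\[
\Pi_k \, \Omega_{1,\beta'}\big((\gamma_i)_{i \notin S}, \delta'\big) \otimes \Omega_{0,\beta''}\big(\delta'', (\gamma_i)_{i \in S}\big),
\]
where $\delta'$ and $\delta''$ are homogeneous classes of the same parity. The second factor vanishes unless it has an even number of odd insertions. So if $\delta'$ is odd in a nonzero term, then some $\gamma_i$ with $i \in S$ is odd. Thus the first factor has at most $k$ odd insertions and fewer than $n$ markings, and it vanishes by induction.

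It follows that $\xi$ is orthogonal to all pushforwards from the boundary. It is orthogonal to $\eta_A$ for $|A| \neq k$, by comparison of Hodge types. For $|A| = k$, its pairing with $\eta_A$ equals that of $\Omega_{1,\beta}(\gamma_1, \dots, \gamma_n)$, which is zero by Proposition~\ref{prop:orthogonal}. By Lemma~\ref{lem:generators}, the odd class $\xi$ is orthogonal to all of $H^\odd(\MM_{1,n})$, and Poincar\'e duality gives $\xi = 0$. \qed

\end{document}
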